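\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\title{Cotangent bundles distinguish the exotic spheres of dimension $4k-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed exact Lagrangian in the cotangent bundle of a homotopy sphere of dimension $4k-1\geq 7$ is diffeomorphic to the base. Hence, in these dimensions, homotopy spheres with symplectomorphic cotangent bundles are diffeomorphic. This includes Milnor's $7$-spheres. The new ingredient is a signature theorem for generating functions. It also shows that a fake lens space with fundamental group of odd order is determined up to PL homeomorphism by its cotangent bundle.
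\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

The arborealization program aims to describe a Weinstein manifold through the differential topology of its skeleton. \'Alvarez-Gavela, Eliashberg and Nadler showed that arboreal singularities have unique smooth models \cite{AGEN23}, and that an arboreal skeleton with its orientation structure determines the Weinstein manifold around it \cite{AGEN20}. They need smooth models, and not merely topological ones, because homeomorphic skeleta can have different symplectic thickenings \cite{Ab12a}.

In the opposite direction, one wants to know how much of the smooth structure of a skeleton is remembered by the symplectic manifold. For a skeleton without singularities this is the well-known question of whether the symplectic manifold $T^*M$ determines the closed manifold $M$ up to diffeomorphism. The basic test case is that of exotic spheres, and we settle it in every dimension $4k-1\geq7$.

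\begin{theorem}\label{thm:main}
Let $M$ be a homotopy sphere of dimension $n=4k-1\geq 7$. Then every closed exact Lagrangian submanifold of $T^*M$ is diffeomorphic to $M$.
\end{theorem}

A simply connected Lagrangian is exact, so we obtain the following, with no condition at infinity on the symplectomorphism.

\begin{cor}\label{cor:main}
Two homotopy spheres of dimension $4k-1\geq7$ have symplectomorphic cotangent bundles if and only if they are diffeomorphic.
\end{cor}

For example, the $28$ oriented homotopy $7$-spheres fall into $15$ diffeomorphism types. Their cotangent bundles are all diffeomorphic to $S^7\times\R^7$, and they give $15$ different symplectic manifolds.

To describe what was known, let $\Theta_n$ be the group of oriented homotopy $n$-spheres, and $bP_{n+1}\subset\Theta_n$ the subgroup of those which bound parallelizable manifolds \cite{KM63}. For a closed exact Lagrangian $L$ in the cotangent bundle of a closed connected manifold $M$, the projection $\pi:L\to M$ is a homotopy equivalence \cite{Ab12b,Kr13}, and indeed a simple one \cite{AK18}. Abouzaid \cite{Ab12a} proved that a Lagrangian homotopy sphere in $T^*S^{4k+1}$ lies in $bP_{4k+2}$. Ekholm, Kragh and Smith \cite{EKS16} extended this to all odd dimensions $n\geq5$, and showed that $T^*\Sigma$ determines the class of $\Sigma$ in $\Theta_n/bP_{n+1}$ up to sign. Further constraints on bordism classes and normal invariants are proved in \cite{PS24,AACK25}.

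These results do not detect the subgroup $bP_{4k}$, whose order grows faster than exponentially in $k$ and which is all of $\Theta_n$ for $n=7$ and $11$. To our knowledge, no exotic sphere in $bP_{4k}$ was known to have a cotangent bundle different from $T^*S^{4k-1}$. Our contribution to Theorem~\ref{thm:main} is the detection of this subgroup; for the quotient we rely on \cite{Ab12a,EKS16}.

Arnold's nearby Lagrangian conjecture, that $L$ is Hamiltonian isotopic to the zero-section, would have implied that $T^*M$ always determines $M$. A counterexample for $M=S^9\times S^{N-1}$, with $L$ diffeomorphic to $M$, has recently been announced \cite{OAI26}.

The same method applies to other invariants defined by signatures of coboundaries. For a flat unitary bundle $E$ on a closed oriented manifold $M$ of odd dimension, let $\rho(M;E)\in\R$ denote the invariant of Atiyah, Patodi and Singer \cite{APS75}.

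\begin{theorem}\label{thm:rho}
Let $M$ be a closed connected oriented manifold of odd dimension, and $L\subset T^*M$ a closed exact Lagrangian whose stable Gauss map $L\to U/O$ is null-homotopic. Orient $L$ so that $\pi$ has degree one. Then $\rho(L;\pi^*E)=\rho(M;E)$ for every flat unitary bundle $E$ on $M$.
\end{theorem}

By a \emph{fake lens space} we mean a closed smooth manifold homotopy equivalent to a lens space. When the fundamental group has odd order, the hypothesis on the Gauss map holds automatically.

\begin{cor}\label{cor:lens}
Let $M$ be a fake lens space of dimension at least $5$ with fundamental group of odd order. Then every closed exact Lagrangian in $T^*M$ is PL homeomorphic to $M$. In particular, the symplectic manifold $T^*M$ determines $M$ up to PL homeomorphism.
\end{cor}

We now outline the proof of Theorem~\ref{thm:main}. One reduces to $M=S^n$. By work of Abouzaid, Courte, Guillermou and Kragh \cite{ACGK25}, $L$ has a generating function $f$ defined on a bundle of tubes over $S^n$. For $n=4k-1$ this bundle has finite order $m$, so it extends over the complement $N$ of $m$ balls in $S^{n+1}$. Extending $f$ as well produces a framed manifold $W$ bounded by $m$ copies of $L$. The main point is that $W$ has signature zero.

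To see this we use the difference function $\delta(\xi,\xi')=f(\xi)-f(\xi')$ and the involution $\iota$ which exchanges $\xi$ and $\xi'$. On the cohomology associated with $\delta$, the form $\int\alpha\cup\iota^*\beta$ is the intersection form of $N$. On the part contributed by the critical value $0$, it is the intersection form of $W$. The remaining critical points come from the double points of an immersion $W\to T^*N$. Because $L$ is embedded, none of them lies on the boundary, and this forces their total contribution to the signature to vanish. This is the Signature Theorem~\ref{thm:signature}. A separate argument, using the algebraic $K$-theory of $\Z$, shows that the framing of $L$ itself bounds.

The duality between the positive and negative parts of a difference function is familiar from generating family homology \cite{FR11,ST13}. Intersection forms twisted by an involution go back to Browder and Livesay \cite{BL73}. The idea of reading the normal invariant of $L$ from its tubes is the subject of \cite{AACK25}. What we add is the comparison of signatures over a base with boundary.

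Our results concern the diffeomorphism type of $L$ and say nothing about its Hamiltonian isotopy class. We do not treat even-dimensional spheres, nor the Kervaire spheres in dimensions $4k+1$.

\section{Tube models}\label{sec:tubes}

\subsection{Tubes and tube functions}

We begin with the class of generating functions that we will use, and the known results about it.

\subsubsection{Basic constructions}

Write points of $\R^r$ as $\xi=(w,y)\in\R\times\R^{r-1}$. The \emph{standard tube of index $j$} is obtained from the half-space $\{w\leq0\}$ by attaching a trivial $j$-handle inside $\R^r$ and rounding the corners. A \emph{tube} is its image under a compactly supported isotopy. Let $\cT_{r,j}$ be the space of these tubes \cite{Wa82}. For a compact manifold $N$, a smooth map $N\to\cT_{r,j}$ is the same as a bundle of tubes $T\subset N\times\R^r$.

\begin{definition}
A \emph{tube function} on $T$ is a smooth function $f:T\to(-\infty,0]$ which equals $w$ outside a compact set, and such that on each fiber $0$ is a regular value whose preimage is the boundary of the tube.

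We say $f$ is \emph{regular} if the fiberwise derivative $\p_\xi f$ is transverse to zero, both over $N$ and over $\p N$.
\end{definition}

The tube functions on a given bundle form a nonempty convex set. For regular $f$, the \emph{critical manifold} $W=\{\p_\xi f=0\}$ is compact, of the same dimension as $N$, and $\p W$ is its part over $\p N$. The function $f$ \emph{generates} the Lagrangian and Legendrian immersions
$$
W\to T^*N,\quad (x,\xi)\mapsto(x,\p_xf),\qquad\qquad W\to J^1N,\quad (x,\xi)\mapsto(x,\p_xf,f).
$$

Let $\pi:W\to N$ be the projection. The map $\p_\xi f$ trivializes the normal bundle of $W$ in $N\times\R^r$, which gives an isomorphism
\begin{equation}\label{eq:framing}
TW\oplus\R^r\simeq\pi^*TN\oplus\R^r .
\end{equation}
We always use \eqref{eq:framing} to transport an orientation or a stable framing of $N$ to $W$. This commutes with passing to the boundary. The degree of $\pi$ is then the signed count of critical points in a generic fiber, namely $(-1)^j$.

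\subsubsection{Stabilization}

One stabilizes a tube function by adding a nondegenerate quadratic form in new variables and cutting off at infinity; see \cite{ACGK25}. This does not change the critical manifold or the immersions it generates. On tubes it induces maps $\cT_{r,j}\to\cT_{r+1,j}$ and $\cT_{r,j}\to\cT_{r+1,j+1}$, whose colimit is Waldhausen's stable tube space $\cT$. By stabilizing we can always make $j$ even.

Rotating the handle of the standard tube in the $y$-variables gives a family of tubes parametrized by a Grassmannian, and in the limit the \emph{rigid tube map} $BO\to\cT$. A bundle of rigid tubes carries a tube function with a single, nondegenerate, critical point in each fiber.

\begin{theorem}[\cite{ACGK25}]\label{thm:ACGK}
Let $M$ be a closed connected manifold and $L\subset T^*M$ a closed exact Lagrangian.
\begin{enumerate}
\item The stable Gauss map $L\to U/O$ vanishes on all homotopy groups.
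\item If it is null-homotopic, then $L$ is generated by a regular tube function on a bundle of tubes over $M$.
\end{enumerate}
In particular, (2) applies whenever $M$ is a homotopy sphere.
\end{theorem}

\begin{theorem}[\cite{Wa82,Bo84}]\label{thm:rational}
The rigid tube map $BO\to\cT$ induces isomorphisms on rational homotopy and rational homology. In particular, $\pi_{4k-1}(\cT)$ is a torsion group.
\end{theorem}

\subsubsection{Extension over a bordism}

\begin{definition}\label{def:admissible}
A regular tube function $f$ over $N$ is \emph{admissible} if
\begin{itemize}
\item[(i)] the Legendrian immersion $W\to J^1N$ is injective;
\item[(ii)] the Lagrangian immersion $\p W\to T^*\p N$ generated by the restriction of $f$ over $\p N$ is injective.
\end{itemize}
\end{definition}

The Lagrangian $W\to T^*N$ is allowed to have double points.

\begin{lemma}\label{lem:extension}
Let $T$ be a bundle of tubes over $N$. Any regular tube function over $\p N$ which generates an embedded Lagrangian extends to an admissible tube function on $T$.
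\end{lemma}

\begin{proof}
Extend the function using a partition of unity on $N$. Regularity and condition (i) hold over $\p N$, and hence over a collar of $\p N$. Away from a smaller collar, perturb $f$ in a compact neighborhood of its fiberwise critical set. By Thom transversality a generic perturbation is regular.

A failure of (i) is a triple $(x,\xi,\xi')$, with $\xi\neq\xi'$, at which $f(x,\xi)-f(x,\xi')$ vanishes together with its differential. These are $\dim N+2r+1$ equations in $\dim N+2r$ unknowns. The $1$-jets of $f$ at the two points can be varied independently, so generically there is no solution.
\end{proof}

\subsection{Compact models}\label{ss:compact}

Let $f$ be a tube function on $T$. Choose $R$ so large that $f=w$ on a neighborhood of $\{f\leq-R\}=\{w\leq-R\}$. Since $f=w$ for $|y|$ large, we may add a point at infinity to the $y$-space $\R^{r-1}$. The region $\{f\geq -R\}$ then becomes a bundle of compact oriented cobordisms
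$$
C\subset N\times\R\times S^{r-1},\qquad f:C\to[-R,0].
$$
Its fiberwise boundary consists of $\p_-C=f^{-1}(-R)=N\times S^{r-1}$ and $\p_+C=f^{-1}(0)$. Each fiber $C_x$ is obtained from a collar of $\p_-C_x$ by attaching one $j$-handle. Therefore
\begin{equation}\label{eq:rank-one}
H^*(C_x,\p_-C_x;\Z)=\Z\ \text{ in degree } j,\qquad H^*(C_x,\p_+C_x;\Z)=\Z\ \text{ in degree } r-j,
\end{equation}
and these two local systems on $N$ are dual to each other.

\subsection{The framed class of a critical manifold}

Let $\pi_n^s\to K_n(\Z)$ be the homomorphism induced by the unit map $QS^0\to K(\Z)$. We need two facts about it. The first is the smooth Riemann--Roch theorem of Dwyer, Weiss and Williams, in the case of constant coefficients.

\begin{theorem}[\cite{DWW03}]\label{thm:DWW}
Consider a smooth bundle over $B$ whose fibers are compact manifolds, possibly with boundary, with free integral homology. The composition of its Becker--Gottlieb transfer $B\to QS^0$ with the unit $QS^0\to K(\Z)$ is homotopic to the map which classifies the alternating sum of the local systems of fiberwise homology.
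\end{theorem}

\begin{theorem}[\cite{Qu76}]\label{thm:Quillen}
The map $\pi^s_{4k-1}\to K_{4k-1}(\Z)$ is injective on the image of $J:\pi_{4k-1}(O)\to\pi^s_{4k-1}$.
\end{theorem}

Give $S^n$ the stable framing which extends over the ball.

\begin{prop}\label{prop:framed}
Let $n=4k-1$, and let $L$ be the critical manifold of a regular tube function over $S^n$, framed by \eqref{eq:framing}. If its class $[L]\in\pi_n^s$ lies in the image of $J$, then $[L]=0$.
\end{prop}

\begin{proof}
Glue $S^n\times D^r$ to $C$ along $\p_-C$, and extend $f$ by a fixed function on $D^r$ whose only critical point is a nondegenerate minimum. We obtain a bundle $\widehat C\to S^n$ of compact manifolds with free homology. The fiberwise gradient of $f$ points outward along the boundary, and vanishes transversely along $L\sqcup S^n$.

The transfer of a smooth bundle is represented, through the Pontryagin--Thom construction, by the zero set of any such vertical vector field, with the normal framing given by the derivative of the field; see \cite{BG75,BM76}. On $L$ this is the framing \eqref{eq:framing}, while the component $S^n$ contributes a constant map. Hence the transfer $S^n\to QS^0$ has class $[L]$ in $\pi_n^s$.

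The local systems of fiberwise homology are constant, since $S^n$ is simply connected. By Theorem~\ref{thm:DWW}, $[L]$ maps to zero in $K_n(\Z)$. The assertion now follows from Theorem~\ref{thm:Quillen}.
\end{proof}

\section{The signature theorem}\label{sec:signature}

In this section we compare the signature of a critical manifold with that of its base. We first state the result and derive the theorems of the introduction from it. Its proof occupies Sections~\ref{ss:difference}--\ref{ss:conclusion}.

\subsection{Signatures of critical manifolds}

Let $Z$ be a compact oriented manifold of dimension $2d$ and $E$ a flat unitary bundle on $Z$. The \emph{intersection form} $\int_Z a\cup\bar b$ on $H^d(Z,\p Z;E)$ is Hermitian for $d$ even, and becomes Hermitian after multiplication by $\sqrt{-1}$ for $d$ odd. It may be degenerate. We write $\sign(Z;E)$ for its signature, and $\sign Z$ when $E=\C$.

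\begin{theorem}\label{thm:signature}
Let $N$ be a compact oriented manifold of even dimension, and let $W$ be the critical manifold of an admissible tube function of even index over $N$. Then for every flat unitary bundle $E$ on $N$ we have
$$
\sign(W;\pi^*E)=\sign(N;E).
$$
\end{theorem}

For closed $N$ this follows from \eqref{eq:framing} and the index theorem. The content of the statement is that there is no correction term from the boundary.

\subsection{Homotopy spheres}

\begin{prop}\label{prop:bP}
Let $n=4k-1\geq7$, and let $L\subset T^*S^n$ be a Lagrangian homotopy sphere which bounds a parallelizable manifold. Then $L$ is diffeomorphic to $S^n$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:bP} using Theorem~\ref{thm:signature}]
By Theorem~\ref{thm:ACGK}, $L$ is generated by a regular tube function $f$. Its bundle of tubes defines a class $\tau\in\pi_n(\cT_{r,j})$. By Theorem~\ref{thm:rational}, after stabilizing we may assume that $j$ is even and $m\tau=0$ for some $m\geq1$. Frame $L$ by means of this stabilized function.

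Let $N$ be the complement in $S^{n+1}$ of $m$ open round balls with disjoint closures. Identify each boundary component with $S^n$, preserving orientation, and place over it a copy of $f$. The manifold $N$ is obtained from its boundary by attaching $m-1$ one-handles and one $(n+1)$-cell. The obstruction to extending the bundle of tubes over that cell is $m\tau=0$. So the bundle extends over $N$, and by Lemma~\ref{lem:extension} the functions extend to an admissible tube function.

Let $W$ be its critical manifold. The standard stable framing of $S^{n+1}$ induces a stable framing of $W$, and the framed boundary of $W$ is $m$ copies of $L$. Since $H^{2k}(N,\p N;\C)=0$, Theorem~\ref{thm:signature} gives
$$
\sign W=0 .
$$

Since $L\in bP_{4k}$, every stable framing of $L$ has its class in the image of $J$, see \cite[\S4]{KM63}. By Proposition~\ref{prop:framed}, our framing of $L$ therefore extends over a compact manifold $P$ with $\p P=L$. Glue $m$ copies of $-P$ to $W$. The result is a closed stably framed manifold, so its signature is zero by Hirzebruch's theorem. Additivity of the signature gives
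$$
m\sign P=\sign W=0 .
$$
A homotopy sphere of dimension $4k-1\geq7$ which bounds a stably parallelizable manifold of signature zero is diffeomorphic to $S^{4k-1}$, by \cite[Theorem 7.5]{KM63} and the $h$-cobordism theorem.
\end{proof}

The hypothesis of the proposition always holds.

\begin{theorem}[\cite{Ab12a,EKS16}]\label{thm:EKS}
For odd $n\geq5$, every Lagrangian homotopy sphere in $T^*S^n$ bounds a parallelizable manifold.
\end{theorem}

To pass from $S^n$ to an exotic base we use a cut-and-paste argument of the kind introduced in \cite{EKS16}. We include the proof because we need to keep track of orientations.

\begin{lemma}\label{lem:transplant}
Let $M$ be a closed connected oriented manifold of dimension $n\geq7$, and $L\subset T^*M$ a closed connected oriented Lagrangian whose projection has degree one. Then for every $\Sigma\in\Theta_n$, the manifold $L\#\Sigma$ has a Lagrangian embedding in $T^*(M\#\Sigma)$.
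\end{lemma}

\begin{proof}
Over a neighborhood of a regular value of the projection, $L$ is a union of disjoint graphs of differentials $dg_1,\dots,dg_s$. Choose oriented coordinates $x=(x',x_n)$ centered at this value so that the numbers $c_i=\p_{x_n}g_i(0)$ are distinct, and normalize $g_i(0)=0$. Put $l_i=g_i-c_ix_n$.

Let $\beta$ be a cut-off function supported in $(-1,1)$ and equal to $1$ near $0$, and set $\chi=\beta(|x'|/\eps^2)\,\beta(x_n/\eps)$. On the support of $\chi$ we have $l_i=O(\eps^2)$ and $\p_{x_n}l_i=O(\eps)$, so $\p_{x_n}(\chi l_i)=O(\eps)$. Thus for small $\eps$ the graphs remain disjoint when $g_i$ is replaced by $g_i-\chi l_i$. We may therefore assume that $g_i=c_ix_n$ near the origin.

Present $\Sigma$ as the twisted sphere of a diffeomorphism $\varphi$ of $\R^{n-1}$ supported in a sufficiently small ball. Then $M\#\Sigma$ is obtained by cutting $M$ along this ball in $\{x_n=0\}$ and regluing by $\varphi$. The functions $g_i$ are invariant under $\varphi$, so they remain smooth, and we obtain an embedded Lagrangian in $T^*(M\#\Sigma)$. Each sheet of $L$ has been changed by a connected sum with $\pm\Sigma$, where the sign is the local degree of the projection. These signs add up to $1$.
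\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L\subset T^*M$ be a closed exact Lagrangian. The projection is a homotopy equivalence \cite{Ab12b,Kr13}, so $L$ is a homotopy sphere. Orient it so that the projection has degree one. By Lemma~\ref{lem:transplant} with $\Sigma=-M$, the homotopy sphere $L\#(-M)$ has a Lagrangian embedding in $T^*S^n$. It is standard by Theorem~\ref{thm:EKS} and Proposition~\ref{prop:bP}. Hence $L=M$ in $\Theta_n$.
\end{proof}

\subsection{Rho invariants and lens spaces}

Recall from \cite{APS75} that, with a fixed choice of sign convention, a flat unitary bundle $E$ on a compact oriented even-dimensional manifold $Z$ satisfies
\begin{equation}\label{eq:APS}
\rho(\p Z;E)=\rk E\cdot\sign Z-\sign(Z;E).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
By Theorem~\ref{thm:ACGK}, $L$ is generated by a regular tube function. Let $\tau:M\to\cT$ classify its bundle of tubes. By Theorem~\ref{thm:rational}, the map of oriented bordism groups
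$$
\Omega_*(M\times BO)\otimes\Q\to\Omega_*(M\times\cT)\otimes\Q
$$
is onto. Hence, for some $m\geq1$, there is an oriented bordism $N\to M\times\cT$ from $m$ copies of $(\mathrm{id},\tau)$ to a closed manifold $M'$ carrying a bundle of rigid tubes. Since $N$ is compact, after stabilizing we may assume that the tubes lie in some $\cT_{r,j}$ with $j$ even.

Over each copy of $M$ take the function generating $L$. Over $M'$ take a tube function with a single nondegenerate critical point in each fiber. The latter generates the graph of a $1$-form, and its critical manifold is $M'$ with the given orientation. By Lemma~\ref{lem:extension} these functions extend to an admissible tube function over $N$. Its critical manifold $W$ is a bordism from $m$ copies of $L$ to $M'$.

Pull $E$ back to $N$ and $W$. By Theorem~\ref{thm:signature}, applied to $E$ and to $\C$, the right-hand side of \eqref{eq:APS} is the same for $W$ and for $N$. Therefore
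$$
m\,\rho(L;\pi^*E)-\rho(M';E)=m\,\rho(M;E)-\rho(M';E),
$$
which gives the assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lens}]
Let $L\subset T^*M$ be a closed exact Lagrangian and $n=\dim M$. By \cite{AK18} the projection is a simple homotopy equivalence, so $L$ is a fake lens space with the same Reidemeister torsion as $M$.

The group $\pi_i(U/O)$ is $\Z$ for $i\equiv1$ mod $4$, and is $0$ or $\Z/2$ otherwise. Since $\pi_1L$ is cyclic of odd order, $H^i(L;\pi_i(U/O))=0$ for $0<i<n$. So the stable Gauss map factors, up to homotopy, as the collapse $L\to S^n$ followed by some $\gamma\in\pi_n(U/O)$. Its pull-back to the universal cover of $L$ is $|\pi_1L|\cdot\gamma$, which vanishes by Theorem~\ref{thm:ACGK}(1). As $|\pi_1L|$ is odd, $\gamma=0$.

By Theorem~\ref{thm:rho}, all the $\rho$-invariants of $L$ and $M$ agree. For a finite fundamental group they determine Wall's invariant $\rho$, see \cite[\S2]{APS75}. Fake lens spaces of dimension at least $5$ with fundamental group of odd order are classified up to PL homeomorphism by this invariant and the Reidemeister torsion \cite[Theorem 14E.7]{Wall99}. This proves the first assertion. The second follows because a Lagrangian with finite fundamental group is exact.
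\end{proof}

\subsection{The difference function}\label{ss:difference}

For the rest of the paper we keep the hypotheses of Theorem~\ref{thm:signature}, and put $\dim N=2d$. Unless stated otherwise, cohomology has coefficients in the pull-back of $E$.

\subsubsection{Critical points}

Let $C$ be the compact model of Section~\ref{ss:compact}. Set
$$
X=C\times_NC,\qquad \delta(x,\xi,\xi')=f(x,\xi)-f(x,\xi'),\qquad \iota(x,\xi,\xi')=(x,\xi',\xi).
$$
Then $X$ is a compact oriented manifold with corners of dimension $2d+2r$, and $\delta\circ\iota=-\delta$. Its boundary is $A\cup\iota A\cup B$, where
$$
A=(\p_-C\times_NC)\cup(C\times_N\p_+C),\qquad B=X|_{\p N}.
$$

The critical points of $\delta$ are the pairs of points of $W$ with the same image in $T^*N$. They include the diagonal, which we identify with $W$. Near it we have
\begin{equation}\label{eq:uv}
\delta=\langle u,v\rangle,\qquad u=\xi-\xi',\qquad v=\int_0^1\p_\xi f(x,\xi'+tu)\,dt ,
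\end{equation}
and $\iota$ takes $(u,v)$ to $(-u,v)$. By regularity, $(u,v)$ is a submersion near $W$ with zero set $W$, and it remains a submersion on $B$. So $(u,v)$ are fiber coordinates on a trivial tubular neighborhood of $W$, and $W$ is a Morse--Bott critical manifold.

By condition (i) of Definition~\ref{def:admissible}, the other critical points form a compact set on which $\delta\neq0$. By condition (ii), the restriction $\delta|_B$ has no critical points outside $\p W$.

Fix $\eps>0$ so small that $|\delta|>\eps$ at all critical points outside $W$, and $f(W)\subset(-R+\eps,-\eps)$. Then $\pm\eps$ are regular values of $\delta$ on $X$ and on all its faces. Indeed, if $|\delta|=\eps$ and one of $\xi,\xi'$ lies in $\p_\pm C$, then the other lies in the interior of its fiber and is not a fiberwise critical point.

Choose a vector field $\zeta$ on $X$ with the following properties:
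\begin{itemize}
\item[-] $d\delta(\zeta)<0$ away from the critical points of $\delta$;
\item[-] $\zeta$ is tangent to $B$, points outward along $A$, and points inward along $\iota A$;
\item[-] $\zeta=-v\,\p_u-u\,\p_v$ near $W$.
\end{itemize}
The conditions are convex, so it is enough to satisfy them locally. Near $A\cup\iota A$ take the negative fiberwise gradient of $\delta$. At the other points of $B\setminus\p W$ use the fact that $d(\delta|_B)\neq0$.

\subsubsection{Filtration and duality}

For $a\in\{-\infty,-\eps,\eps,\infty\}$, let $Y_a=A\cup\{\delta\leq a\}$. For $a<b$ in this set, define
$$
H^*(a,b)=H^*(Y_b,Y_a),\qquad K^*(a,b)=H^*(Y_b\cup B,\,Y_a\cup B).
$$
There is a natural map $K^*(a,b)\to H^*(a,b)$. For $a<b<c$ there is an exact sequence
\begin{equation}\label{eq:les}
\cdots\to K^i(b,c)\to K^i(a,c)\to K^i(a,b)\to K^{i+1}(b,c)\to\cdots
\end{equation}
and likewise for $H^*$.

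The boundary of the compact manifold $X_{[a,b]}=\{a\leq\delta\leq b\}$ consists of three pieces with disjoint interiors: its intersections with $Y_a$, with $\iota Y_{-b}$, and with $B$. By excision, $K^*(a,b)$ is the cohomology of $X_{[a,b]}$ relative to the first and third pieces, while $\iota^*$ identifies $H^*(-b,-a)$ with its cohomology relative to the second. Poincar\'e--Lefschetz duality therefore gives perfect sesquilinear pairings
\begin{equation}\label{eq:duality}
K^i(a,b)\times H^{2d+2r-i}(-b,-a)\to\C,\qquad(\alpha,\beta)\mapsto\int_{X_{[a,b]}}\alpha\cup\iota^*\bar\beta .
\end{equation}
Under these pairings the sequence \eqref{eq:les} is dual, up to signs, to the sequence for $H^*$ and the triple $-c<-b<-a$.

The next lemma is the essential consequence of condition (ii).

\begin{lemma}\label{lem:outer}
The maps $K^*(\eps,\infty)\to H^*(\eps,\infty)$ and $K^*(-\infty,-\eps)\to H^*(-\infty,-\eps)$ are isomorphisms.
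\end{lemma}

\begin{proof}
The map $K^*(a,b)\to H^*(a,b)$ lies in an exact sequence whose third term is $H^*(B\cap Y_b,B\cap Y_a)$. The field $\zeta$ is tangent to $B$, and $d\delta(\zeta)<0$ on $B\cap\{|\delta|\geq\eps\}$. Its trajectories can leave $X$ only through $A$, and they do so transversely. Hence its flow deformation retracts $B$ onto $B\cap Y_\eps$, and $B\cap Y_{-\eps}$ onto $B\cap A$. In both cases the third term vanishes.
\end{proof}

\subsection{Two intersection forms}

Put $\ell=d+r$, which is half the dimension of $X$, and set
$$
V_0=K^\ell(-\eps,\eps),\qquad V_1=K^\ell(-\infty,\infty).
$$
Composing \eqref{eq:duality} with the map $K^\ell\to H^\ell$ in the second variable gives forms $q_0$ on $V_0$ and $q_1$ on $V_1$.

\begin{prop}\label{prop:forms}
There is a sign $c=\pm1$ such that $c\,q_0$ is isomorphic to the intersection form of $W$, and $c\,q_1$ is isomorphic to the intersection form of $N$.
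\end{prop}

\begin{proof}
We start with $q_0$. Let $S\subset X_{[-\eps,\eps]}$ be the set of points whose forward $\zeta$-trajectory converges to $W$. It is a disk bundle over $W$, given near $W$ by $u=v$, and its normal bundle is trivial of rank $r$. The flow deformation retracts the complement of $S$ onto $X_{[-\eps,\eps]}\cap Y_{-\eps}$, preserving $B$. Hence multiplication by the Thom class $U_0$ of $S$ gives an isomorphism
$$
H^d(W,\p W)\simeq H^d(S,S\cap B)\simeq V_0 .
$$
The submanifolds $S$ and $\iota S$ meet only along $W$, because $\delta>0$ on $S\setminus W$. By \eqref{eq:uv} they meet transversely. So $U_0\cup\iota^*U_0$ is the Thom class of the normal bundle of $W$, trivialized by $(u,v)$, up to a sign depending only on $r$. As $\iota$ fixes $W$ pointwise, we get
$$
q_0(a\,U_0,\,b\,U_0)=c_0\int_Wa\cup\bar b,
$$
where the sign $c_0$ depends only on $d$ and $r$.

Next consider $q_1$. The fiber of the pair $(X,A)$ over $x\in N$ is the product of the pairs $(C_x,\p_-C_x)$ and $(C_x,\p_+C_x)$. By \eqref{eq:rank-one} its integral cohomology is $\Z$, in degree $r$. The resulting local system on $N$ is trivial, being the tensor product of a rank one system with its dual. Hence there is a Thom class $U_1\in H^r(X,A;\Z)$, and multiplication by it gives an isomorphism $H^d(N,\p N)\simeq V_1$. By Poincar\'e--Lefschetz duality in the fiber, $U_1\cup\iota^*U_1$ has fiber integral $\pm1$. This number is locally constant on the connected space $\cT_{r,j}$. Thus
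$$
q_1(a\,U_1,\,b\,U_1)=c_1\int_Na\cup\bar b,
$$
where the sign $c_1$ depends only on $d$, $r$ and $j$.

It remains to check that $c_0=c_1$, and this can be done in one example. Take $N=S^d\times S^d$, and a constant family of tube functions with a single nondegenerate critical point. Then $W=N$ as oriented manifolds, since $j$ is even. There are no critical points outside $W$, so restriction and extension by zero identify $H^*(-\eps,\eps)$ with $H^*(-\infty,\infty)$, also with integer coefficients. This identification takes $U_0$ to $\pm U_1$ and $q_0$ to $q_1$. The intersection form of $N$ is nonzero, so $c_0=c_1$.
\end{proof}

\subsection{Conclusion of the proof}\label{ss:conclusion}

We use the following standard fact. If a subspace $I$ of a finite-dimensional Hermitian space satisfies $I\subset I^\perp$, then the restriction of the form to $I^\perp$ has the same signature as the form itself. This holds also for degenerate forms, as one sees by dividing by the radical.

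\begin{proof}[Proof of Theorem~\ref{thm:signature}]
If $d$ is odd, multiply all forms by $\sqrt{-1}$. By Proposition~\ref{prop:forms}, $q_0$ and $q_1$ are then Hermitian, and it suffices to show that they have the same signature. Consider the maps
$$
V_0\xleftarrow{\ \phi_0\ }V\xrightarrow{\ \phi_1\ }V_1,\qquad V=K^\ell(-\eps,\infty),
$$
from the sequences \eqref{eq:les}. For $\alpha,\beta\in V$, the product $\alpha\cup\iota^*\bar\beta$ is a class relative to both $\{\delta\leq-\eps\}$ and $\{\delta\geq\eps\}$. Its integral over $X$ therefore equals its integral over $X_{[-\eps,\eps]}$. In other words,
$$
\phi_0^*q_0=\phi_1^*q_1 .
$$
So the restrictions of $q_0$ to $\im\phi_0$ and of $q_1$ to $\im\phi_1$ have the same signature. We will show that each of these images has the form $I^\perp$ with $I\subset I^\perp$.

Let $I_1$ be the image of $K^\ell(\eps,\infty)\to V_1$. This map factors through $V$, so $I_1\subset\im\phi_1$. By exactness, $\im\phi_1$ is the kernel of $V_1\to K^\ell(-\infty,-\eps)$. By \eqref{eq:duality}, this kernel is the annihilator of the image of
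$$
H^\ell(\eps,\infty)\to H^\ell(-\infty,\infty).
$$
By Lemma~\ref{lem:outer}, the latter image is that of $I_1$ under $V_1\to H^\ell(-\infty,\infty)$. Hence $\im\phi_1=I_1^\perp$.

Let $I_0$ be the image of the coboundary map $K^{\ell-1}(-\infty,-\eps)\to V_0$. This map factors through the coboundary map to $V$, so $I_0\subset\im\phi_0$. By exactness, $\im\phi_0$ is the kernel of the coboundary map $V_0\to K^{\ell+1}(\eps,\infty)$. By \eqref{eq:duality}, this kernel is the annihilator of the image of
$$
H^{\ell-1}(-\infty,-\eps)\to H^\ell(-\eps,\eps).
$$
By Lemma~\ref{lem:outer}, the latter image is that of $I_0$ under $V_0\to H^\ell(-\eps,\eps)$. Hence $\im\phi_0=I_0^\perp$.

We conclude that
$$
\sign q_0=\sign\big(q_0|_{I_0^\perp}\big)=\sign\big(q_1|_{I_1^\perp}\big)=\sign q_1 .
$$
This proves Theorem~\ref{thm:signature}, and with it Theorems~\ref{thm:main} and~\ref{thm:rho}.
\end{proof}

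\end{document}
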